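\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{Remark}[Theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\K}{\mathbb K}
\newcommand{\eps}{\epsilon}
\newcommand{\Fix}{\operatorname{Fix}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\Ho}{\operatorname{H}}
\newcommand{\Hloc}{\operatorname{H}^{\mathrm{loc}}}

\begin{document}

\title[Asymptotically linear systems with two fixed points]{Periodic Orbits of Asymptotically Linear Hamiltonian Systems with More Than One Fixed Point}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We study Hamiltonian diffeomorphisms of $\R^{2n}$ asymptotic to a non-degenerate linear map. If the system is linear outside a compact set, or if the linear map is hyperbolic, we show that two non-degenerate fixed points force simple periodic orbits of every large prime period $p$, and that their number grows at least as a power of $p$. No twist condition is imposed. For an arbitrary asymptotically linear system with non-degenerate fixed points, we prove Abbondandolo's conjecture that a second fixed point forces infinitely many periodic orbits.
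\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and main results}

\subsection{Introduction}
Let $H=Q+h$ be a smooth Hamiltonian on $S^1\times\R^{2n}$, where each $Q_t$ is a quadratic form. Throughout the paper we assume that $Q$ is \emph{non-degenerate}: one is not an eigenvalue of its time-one map $A=\varphi_Q$. We call the system \emph{linear at infinity} if $h$ has compact support, and \emph{asymptotically linear} if $|\nabla h_t(z)|=o(|z|)$ as $|z|\to\infty$, uniformly in $t$. In either case the time-one map $\varphi_H$ has a fixed point (see \cite{CZ}), and linear maps show that it may have no other periodic points. Abbondandolo conjectured that, under suitable non-degeneracy assumptions, a second fixed point forces infinitely many periodic orbits; see \cite[p.~130]{Ab} and the accounts in \cite{Gu,Li,Mas}. We prove this for all asymptotically linear systems whose fixed points are non-degenerate. For systems linear at infinity we obtain a quantitative result which also allows degenerate fixed points.

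The conjecture is the Euclidean counterpart of the Hofer--Zehnder conjecture \cite[p.~263]{HZ}, which in turn is modeled on Franks' theorem \cite{Fr}. On closed manifolds, a homological form of the Hofer--Zehnder conjecture was proved by Shelukhin \cite{Sh} for a class containing the complex projective spaces; see also \cite{Al,AL,BX,CGG}. That proof depends on a bound for the boundary depth which is uniform in the order of iteration. In $\R^{2n}$ the iterates of $\varphi_H$ behave differently from one another at infinity, their periodic orbits need not stay in a compact set, and this bound is not available.

Abbondandolo proved his conjecture in the plane, \cite[Thm.~5.1.9]{Ab}. The results known in all dimensions require a \emph{twist condition}: some isolated, homologically non-trivial fixed point has mean index different from the mean index $\Delta_\infty$ of $Q$. Under this condition, and for finite $\Fix(\varphi_H)$, G\"urel \cite{Gu} found simple orbits of arbitrarily large prime period when $h$ has compact support and $Q$ is autonomous and hyperbolic with real eigenvalues (or with eigenvalues satisfying $|\operatorname{Re}\sigma|>|\operatorname{Im}\sigma|$). Masci \cite{Mas} treated unitary $A$ and rapidly decaying $h$. Li \cite{Li} extended G\"urel's theorem to all non-degenerate $Q$, again for compactly supported $h$. To our knowledge, the twist condition has been removed only in dimension two and, for certain $Q$, in dimension four, \cite{Gu,Li}.

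\subsection{Main results}
Let $m$ be the size of the largest Jordan block of $A$ with eigenvalue on the unit circle. If there are no such eigenvalues, we call $A$ \emph{hyperbolic} and set $m=1$.

\begin{Theorem}\label{thm:count}
Let $H$ be linear at infinity, or asymptotically linear with $A$ hyperbolic. Suppose that $\varphi_H$ has at least two non-degenerate fixed points. Then there is $c>0$ such that, for every sufficiently large prime $p$, the map $\varphi_H$ has at least
\[
c\,(p/\log p)^{1/m}
\]
geometrically distinct simple $p$-periodic orbits. If $A$ acts as a rotation on some invariant symplectic plane, there are at least $cp$ such orbits.
\end{Theorem}

Nothing is assumed about the dimension, the indices or the other fixed points, of which there may be infinitely many. Summing over primes, we get at least a constant times $(k/\log k)^{1+1/m}$ simple orbits of period at most $k$, for large $k$.

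\begin{Remark}
Non-degeneracy of the two points can be replaced by a condition on local homology; see Theorems \ref{thm:dense} and \ref{thm:field}. Some such condition is necessary, by an example in \cite[Sect.~1]{Gu}. Theorem \ref{thm:field} also covers the twist case, where it gives \emph{all} large primes as periods. Thus it strengthens the main theorems of \cite{Gu} and \cite{Li} even under their own hypotheses.
\end{Remark}

The second result places no restriction on $A$ beyond non-degeneracy, and none on the rate at which $|\nabla h|/|z|$ decays.

\begin{Theorem}\label{thm:AL}
Let $H$ be asymptotically linear. Suppose that all fixed points of $\varphi_H$ are non-degenerate and that their number $r$ is at least two. Then $\varphi_H$ has infinitely many simple periodic orbits. More precisely, for every $p$ in a set of positive lower density among the primes, it has a simple periodic orbit with period in $\{p,p^2,\dots,p^r\}$.
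\end{Theorem}

\begin{Remark}
The homological version of the conjecture stated in \cite{Mas} allows degenerate fixed points and arbitrary asymptotically linear systems at the same time. We prove it for the systems of Theorem \ref{thm:count} and for a class of asymptotically unitary systems (Theorem \ref{thm:unitary}), but not in general. We also do not know whether the exponent $1/m$ and the logarithm in Theorem \ref{thm:count} can be improved.
\end{Remark}

The proof of Theorem \ref{thm:count} follows Shelukhin's scheme of playing the Smith inequality against the boundary depth. Like Allais \cite{Al}, we work with generating functions. The Smith inequality has also been used to place mean actions in prescribed intervals, for instance for maps of the disk, in \cite{ACPS}. The new ingredient is Theorem \ref{thm:depth}: the boundary depth of the $k$th iterate grows sublinearly in $k$. For hyperbolic $A$ we cut a long orbit into three pieces and connect their cyclic permutation to the identity in $\mathrm{SO}(3)$, which leads to a logarithmic bound. When $A$ rotates a plane we adapt Usher's displacement argument \cite{Us}. The general case is reduced to these two by deforming $Q$ along an $\mathfrak{sl}_2$-triple.

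The proof of Theorem \ref{thm:AL} uses no bound on the boundary depth. We choose $p$ so that the deviation of each index from the mean index changes sign from period $p^j$ to period $p^{j+1}$, a variant of the index recurrence of \cite{LZ}. This forces the barcode to change at every step, while the Smith inequality allows it to change only finitely many times. As in \cite{CGG}, we keep track of the shortest bar.

\subsection{Organization of the paper}
Section \ref{sec:conv} fixes notation and contains a cut-off lemma. Section \ref{sec:depth} sets up the finite-dimensional Morse theory and establishes the bound on the boundary depth. The main theorems and their generalizations are proved in Section \ref{sec:proofs}.

\section{Conventions and notation}\label{sec:conv}

We write $z=(u,v)\in\R^n\times\R^n$ and $\omega(z,z')=\langle v,u'\rangle-\langle v',u\rangle$. Hamilton's equations $\dot z=X_H(z)$ read $\dot u=\partial_vH$, $\dot v=-\partial_uH$. Their flow is $\varphi_H^t$, and $\varphi_H=\varphi_H^1$. A $k$-periodic point of $\varphi_H$ is identified with its trajectory on $[0,k]$, whose \emph{action} is
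\[
\int_0^k\big(H_t(z)-\langle v,\dot u\rangle\big)\,dt .
\]
The orbit is \emph{simple} if $k$ is its minimal period under $\varphi_H$, and \emph{non-degenerate} if $d\varphi_H^k-I$ is invertible there. Two $k$-periodic orbits with different actions are geometrically distinct. A fixed point $x$ regarded as a $k$-periodic orbit is denoted by $x^k$.

The Conley--Zehnder index $\mu$ is normalized as in \cite{Gu}. We write $\Delta(x)$ for the mean index of $x$ (see \cite{SZ}), and $\Delta_\infty$ for the mean index of the origin as an orbit of $Q$. An integer $k\ge1$ is \emph{admissible} if $A^k-I$ is invertible. All powers of a sufficiently large prime are admissible. We view $\supp h$ as a subset of $\R^{2n}$.

Fix a smooth function $\chi\colon\R^{2n}\to[0,1]$ equal to one for $|z|\le1$ and to zero for $|z|\ge2$, and put $\chi_R(z)=\chi(z/R)$.

\begin{Lemma}\label{lem:cut}
Let $H$ be asymptotically linear and $k$ admissible. For large $R$, the Hamiltonians $H$ and $Q+\chi_Rh$ have the same $k$-periodic orbits, and these lie in $\{|z|<R\}$. If $A$ is hyperbolic, $R$ can be taken independent of $k$.
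\end{Lemma}

\begin{proof}
Integrating the bound on $\nabla h$ gives $h=o(|z|^2)$. Hence for every $\delta>0$ there is $C_\delta$ such that $|\nabla h|$ and all $|\nabla(\chi_Rh)|$, $R\ge1$, are at most $\delta|z|+C_\delta$. Since $k$ is admissible, there is $\Gamma$ such that every $k$-periodic solution of $\dot z=X_Q(z)+g(t)$ satisfies $\|z\|_\infty\le\Gamma\|g\|_\infty$. Taking $\delta=1/(2\Gamma)$, we get $\|z\|_\infty\le2\Gamma C_\delta$ for the $k$-periodic orbits of all these Hamiltonians, and any larger $R\geq 1$ works.

If $A$ is hyperbolic, then $\Gamma$ is independent of $k$. Indeed, $z(j+1)=Az(j)+w_j$ with $|w_j|\le\mathrm{const}\,\|g\|_\infty$. In terms of stable and unstable components, the only bounded solution of this recursion is $z(j+1)=\sum_{i\ge0}A^iw^s_{j-i}-\sum_{i\ge1}A^{-i}w^u_{j+i}$.
\end{proof}

In particular $\Fix(\varphi_H)$ is compact, so the number $r$ in Theorem \ref{thm:AL} is finite.

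\section{Discrete action and boundary depth}\label{sec:depth}

The aim of this section is Theorem \ref{thm:depth}. The first two subsections collect standard material in the form we need.

\subsection{Boundary depth}
A smooth function $F$ on a Euclidean space $E$ is \emph{tame} if $\nabla F-L$ is bounded for some invertible symmetric operator $L$. Its gradient flow is then complete and $|\nabla F|\to\infty$ at infinity. So the critical points and the gradient lines joining them lie in a compact set, and Morse theory applies as on a closed manifold. The critical values form a compact set of measure zero.

Put $F^t=\{F\le t\}$ and $F^\infty=E$, and let $F^{-\infty}$ stand for a sublevel set far below all critical values. With coefficients in a field $\K$, set $V^t=\Ho_*(F^t,F^{-\infty})$. The \emph{boundary depth} $\beta(F)$, introduced in \cite{Us}, is the infimum of all $b\ge0$ such that, for every $t$, the kernel of $V^t\to V^\infty$ maps to zero in $V^{t+b}$. For a regular value $t$, let $\nu(F,t)$ be the dimension of this kernel. The maps $V^t\to V^{t'}$ are isomorphisms within an interval of regular values, and therefore
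\begin{equation}\label{eq:gap}
\nu(F,\cdot)=0\ \text{ on every interval of regular values longer than }\beta(F).
\end{equation}
If $F$ and $G$ are tame and $|F-G\circ\vartheta|\le c$ for a diffeomorphism $\vartheta$, the inclusions of sublevel sets identify the groups $V^\infty$ and give $|\beta(F)-\beta(G)|\le2c$.

A smooth family $F_s$, $s\in[0,1]$, is \emph{tame} if $\nabla F_s-L_s$ is uniformly bounded for a continuous family of invertible $L_s$, and $|\partial_sF_s(w)|\le\mathrm{const}\,(1+|w|^2)$.

\begin{Lemma}\label{lem:deform}
Let $F_s$ be a tame family such that, for all $s$, we have $|\partial_sF_s|\le c$ at the critical points of $F_s$. Then for every $c'>c$ there is a diffeomorphism $\vartheta$ with $|F_1\circ\vartheta-F_0|\le c'$. In particular, $|\beta(F_1)-\beta(F_0)|\le2c$.
\end{Lemma}

\begin{proof}
The set $\{(s,w):\nabla F_s(w)=0\}$ is compact. Choose $\psi\colon[0,1]\times E\to[0,1]$ vanishing near this set and equal to one outside a bounded neighborhood of it on which $|\partial_sF_s|<c'$. The vector field $-\psi\,\partial_sF_s\,\nabla F_s/|\nabla F_s|^2$ is smooth and grows at most linearly. Along its flow $\vartheta_s$ we have $\frac{d}{ds}F_s(\vartheta_s(w))=(1-\psi)\,\partial_sF_s$, which is at most $c'$ in absolute value.
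\end{proof}

Applying the lemma to the segment from $F$ to $\frac12\langle Lw,w\rangle$, we see that $V^\infty$ is one-dimensional and lies in degree $\ind L$.

Suppose that $F$ is a Morse function. By \cite{Ba}, a change of basis preserving degree and filtration splits its Morse complex into one generator with zero differential and pairs $(y,x)$ of critical points with $\partial x=y$. We call these pairs \emph{bars}. They satisfy $F(y)<F(x)$ and $\ind x=\ind y+1$, and $\beta(F)$ is the largest of the differences $F(x)-F(y)$. For regular values $a<b$,
\begin{equation}\label{eq:window}
\dim\Ho_*(F^b,F^a)=\#\{\text{critical points in }F^b\setminus F^a\}-2\,\#\{\text{bars in }F^b\setminus F^a\}.
\end{equation}

\begin{Lemma}\label{lem:sum}
For tame $F$ and $G$, we have $\beta(F\oplus G)\le\max\{\beta(F),\beta(G)\}$.
\end{Lemma}

\begin{proof}
By uniform approximation we may assume that $F$ and $G$ are Morse. Write their complexes as $\K e\oplus C$ and $\K e'\oplus C'$, where $C$ and $C'$ have contractions raising the filtration by at most $\beta(F)$ and $\beta(G)$. The complex of $F\oplus G$ is the tensor product. It is the sum of $\K(e\otimes e')$, $C\otimes(\K e'\oplus C')$ and $e\otimes C'$, and the last two summands inherit the contractions.
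\end{proof}

The \emph{local homology} of an isolated critical point $x$ with value $c$ is the group $\Ho_*(\{F<c\}\cup\{x\},\{F<c\})$. It is also the homology of the Morse complex formed by the critical points near $x$ of a small Morse perturbation of $F$; see \cite{HHM}. It vanishes outside the degrees from $\ind x$ to $\ind x+\dim\ker d^2F(x)$.

\begin{Lemma}\label{lem:nobars}
Suppose that $\nu(F,t)=0$ for all regular $t$. Then the direct sum of the local homology groups of the isolated critical points of $F$ has dimension at most one and lies in degree $\ind L$.
\end{Lemma}

\begin{proof}
For regular $a<b$ we have $V^a\subset V^b\subset V^\infty$, and so $\Ho_*(F^b,F^a)=V^b/V^a$. The sum of these groups over disjoint intervals $(a,b)$ therefore has dimension at most one and lies in degree $\ind L$.

Take finitely many isolated critical points, and center at them disjoint closed balls containing no other critical points. Along a gradient line crossing the outer half of one of these balls, $F$ changes by at least some $e>0$. This remains true, with a uniform $e$, after small perturbations of $F$ and of the metric. Enclose the critical values of the chosen points in disjoint intervals $(a,b)$ with regular ends and $b-a<e$. For a small Morse perturbation of $F$, the local complexes then split off as direct summands of the Morse complexes computing the groups $\Ho_*(F^b,F^a)$.
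\end{proof}

Finally, let $p$ be a prime and let $F$ be invariant under an orthogonal action of $\Z_p$. The restriction $F'$ of $F$ to the fixed subspace is tame, and its critical points are critical for $F$. The Smith inequality \cite[Thm.~III.4.1]{Br} states that, for a finite-dimensional pair of $\Z_p$-complexes, the total mod $p$ Betti number of the fixed pair is at most that of the pair. Regular sublevel sets can be triangulated equivariantly. Hence
\begin{equation}\label{eq:smith}
\dim\Ho_*(F'^{\,b},F'^{\,a};\Z_p)\le\dim\Ho_*(F^b,F^a;\Z_p)
\end{equation}
whenever $a<b$ are regular values of $F$ or infinite. Since $\dim V^\infty=1$, the exact sequence of a triple gives $\dim V^t+\dim\Ho_*(E,F^t)=1+2\nu(F,t)$. So \eqref{eq:smith} and the universal coefficient theorem yield, for regular values $t$ of $F$,
\begin{equation}\label{eq:nu}
\nu(F',t;\Q)\le\nu(F',t;\Z_p)\le\nu(F,t;\Z_p).
\end{equation}

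\subsection{The discrete action}
We use Chaperon's broken trajectories \cite{Ch}. Let $K_t$, $t\in[0,T]$, be the sum of a quadratic form and a function with bounded first and second derivatives. Take a partition $0=t_0\le\dots\le t_d=T$ such that $K$ is smooth on each piece. If the partition is fine enough relative to the bound on the Hessian of $K$, the contraction principle gives, for all $a_j,b_j\in\R^n$, a unique trajectory $(u_j,v_j)$ on $[t_j,t_{j+1}]$ with $u_j(t_j)=a_j$ and $v_j(t_{j+1})=b_j$. Put
\begin{align*}
S_j(a_j,b_j)&=\int_{t_j}^{t_{j+1}}\big(K_t(u_j,v_j)-\langle v_j,\dot u_j\rangle\big)\,dt+\langle b_j,u_j(t_{j+1})-a_j\rangle,\\
F(a,b)&=\sum_{j\in\Z_d}\big(S_j(a_j,b_j)-\langle b_j,a_{j+1}-a_j\rangle\big).
\end{align*}
The first variation formula gives
\begin{equation}\label{eq:grad}
\partial_{a_j}F=v_j(t_j)-b_{j-1},\qquad\partial_{b_j}F=u_j(t_{j+1})-a_{j+1}.
\end{equation}
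Thus the critical points of $F$ are the trajectories with $z(T)=z(0)$, the critical values are their actions, and the kernel of the Hessian is identified with $\ker(d\varphi_K^T-I)$. The broken trajectory of $K$ stays within a bounded distance of the broken trajectory of its quadratic part with the same data. Hence $F$ is tame if the quadratic part has no non-zero closed trajectory. For a family $K^s$, the same variation formula gives
\begin{equation}\label{eq:ds}
\partial_sF=\int_0^T\partial_sK^s_t\,dt,
\end{equation}
where the integral is taken along the broken trajectory. This provides the quadratic bound on $\partial_sF$ for all families of Hamiltonians used below.

Inserting a step with $S_j=0$ adds a non-degenerate quadratic form in new variables, because
\[
-\langle b_{j-1},a_j\rangle-\langle b_j,a_{j+1}-a_j\rangle=-\langle b_{j-1},a_{j+1}\rangle+\langle b_j-b_{j-1},a_j-a_{j+1}\rangle .
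\]
This changes neither $\beta$ nor, up to a shift of degree, the local homology. The same holds for refining the partition: one inserts a step of length zero and slides the new point into place, and $\partial_sF=0$ at the critical points during the slide.

Now let $H$ be linear at infinity. Partition $[0,1]$ into $\ell$ sufficiently small steps, repeat the partition periodically, and let $F_k\colon E_k\to\R$ be the resulting function for $T=k$. It is tame for admissible $k$, and we denote its operator by $L_k$. The group $\Z_k$ acts by shifting time and preserves $F_k$. The fixed subspace of $\Z_p\subset\Z_{pk}$ in $E_{pk}$ is a copy of $E_k$, on which $F_{pk}=pF_k$.

The Morse index of $F_k$ at a non-degenerate orbit is $n\ell k+\mu$; see \cite{RS,Maz}. Since $\mu$ differs from the mean index by less than $n$, a small perturbation shows that, for every fixed point $x$,
\begin{equation}\label{eq:index}
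|\ind x^k-n\ell k-k\Delta(x)|\le n,\qquad|\ind L_k-n\ell k-k\Delta_\infty|\le n .
\end{equation}

For an isolated fixed point $x$, let $\Hloc(x;\K)$ be the local homology of $F_1$ at $x$, regarded as an ungraded vector space. It depends only on the germ of $H$ along the orbit, so it is also defined for asymptotically linear $H$. This is the generating function model of local Floer homology; cf.\ \cite{GG,Maz}. It is one-dimensional when $x$ is non-degenerate.

\subsection{Boundary depth under iteration}

\begin{Theorem}\label{thm:depth}
Let $H$ be linear at infinity. There is a constant $C$ such that
\[
\beta(F_k)\le C\,k^{1-1/m}(\log k)^{1/m}
\]
for every field and every admissible $k\ge2$. If $A$ acts as a rotation on some invariant symplectic plane, then $\beta(F_k)\le C$.
\end{Theorem}

We first treat two special cases, keeping track of the constants. Say that a set $\Sigma\subset\R^{2n}$ \emph{controls} $H=Q+h$ if the following holds for all $\sigma\in[0,1]$ and $j\in\Z$: every trajectory of $Q+\sigma h$ on $[j,j+1]$ that meets $\supp h$ has both ends in $\Sigma$. By Gr\"onwall's inequality, a large ball controls $H$. A trajectory that misses $\supp h$ satisfies $z(j+1)=Az(j)$. Below, $C_0$ denotes absolute constants.

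\begin{Lemma}\label{lem:ell}
Let $P$ be an $A$-invariant symplectic plane with linear Darboux coordinates in which $A|_P$ is a rotation. Let $\pi\colon\R^{2n}\to P=\R^2$ be the projection along the symplectic complement. If $Z=\{|\pi z|\le\rho\}$ controls $H$, then $\beta(F_k)\le C_0\rho^2$ for all admissible $k$.
\end{Lemma}

\begin{proof}
Fix a compactly supported function $g$ on $\R^2$ whose time-one map displaces the closed unit disk. The time-one map of $G(z)=\rho^2g(\pi z/\rho)$ then displaces $Z$. For $\sigma,\tau\in[0,1]$, let $F^{\sigma,\tau}$ be the discrete action of the Hamiltonian equal to $Q+\sigma h$ on $[0,k]$ and to $\tau G$ on $[k,k+1]$. These functions are tame with the same operator. We have $\beta(F^{1,0})=\beta(F_k)$, and $\beta(F^{0,0})=0$ because $F^{0,0}$ is a quadratic form. By \eqref{eq:ds}, changing $\tau$ from $0$ to $1$ changes $\beta$ by at most $2\rho^2\sup|g|$. It remains to show that $\beta(F^{1,1})=\beta(F^{0,1})$.

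Let $z$ be a critical point of $F^{\sigma,1}$. For $0\le j<k$, either $z(j)$ and $z(j+1)$ both lie in $Z$, or $|\pi z(j+1)|=|\pi z(j)|$. So the points $z(0),\dots,z(k)$ lie all in $Z$ or all outside $Z$. The first case is impossible since $z(0)=\varphi_G(z(k))$. Hence $z$ misses $\supp h$ on $[0,k]$, and $\partial_\sigma F^{\sigma,1}=0$ at $z$. Lemma \ref{lem:deform} with $c=0$ finishes the proof.
\end{proof}

\begin{Lemma}\label{lem:hyp}
Let $A$ be hyperbolic, and write $z=z^s+z^u$ for the stable and unstable components. Let $|\cdot|$ be a Euclidean norm for which these components are orthogonal, $|\omega(z,z')|\le|z||z'|$, and
\[
|Az^s|\le e^{-\lambda}|z^s|,\qquad|A^{-1}z^u|\le e^{-\lambda}|z^u|
\]
for some $\lambda\in(0,1]$. If $\{|z|\le\rho\}$ controls $H$, then for all $k\ge1$
\[
\beta(F_k)\le C_0\big(\lambda^{-1}\sup|h|+\rho^2\log k\big).
\]
\end{Lemma}

\begin{proof}
Put $k_0=\lceil1/\lambda\rceil$. We claim that if $k=k_1+k_2+k_3$ with all $k_i\ge k_0$, then
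\begin{equation}\label{eq:three}
\beta(F_k)\le\max_i\beta(F_{k_i})+C_0\rho^2 .
\end{equation}
This implies the lemma by induction. Indeed, for $k<3k_0$ we use the bound $\beta(F_k)\le2k\sup|h|$, which follows from \eqref{eq:ds} for the family $Q+\sigma h$. For $k\ge3k_0$ we split $k$ into three nearly equal parts, each between $k_0$ and $k/2$.

To prove \eqref{eq:three}, consider $F_{k_1}\oplus F_{k_2}\oplus F_{k_3}$. Let $a^i$ be the first $a$-variable and $b^i$ the last $b$-variable of the $i$th summand. The three loops are closed up by the terms $-\sum_i\langle b^i,a^i\rangle$. For $R\in\mathrm{SO}(3)$, let $F^R$ be the function obtained by replacing these terms with
\[
-\sum_{i,j}R_{ij}\langle b^i,a^j\rangle .
\]
For $R=I$ we get the direct sum. For the cyclic permutation matrix with $R_{12}=R_{23}=R_{31}=1$, we get $F_k$. This matrix lies in $\mathrm{SO}(3)$, which is the reason for using three pieces rather than two. So it equals $\exp\Xi$ for a fixed skew-symmetric $\Xi$. We apply Lemma \ref{lem:deform} to the family $F^R$ with $R=\exp(\tau\Xi)$, $\tau\in[0,1]$.

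As in \eqref{eq:grad}, and because $R$ is orthogonal, a critical point of $F^R$ is a triple of trajectories $z_i\colon[0,k_i]\to\R^{2n}$ of $H$ with
\begin{equation}\label{eq:twisted}
z_i(k_i)=\sum_jR_{ij}\,z_j(0).
\end{equation}
If $z_i$ misses $\supp h$, then $|z_i^s(k_i)|\le e^{-1}|z_i^s(0)|$. Otherwise, consider the last unit interval on which it meets $\supp h$. At the end of this interval $|z_i|\le\rho$, and the motion is linear afterwards, so $|z_i^s(k_i)|\le\rho$. Projecting \eqref{eq:twisted} to the stable subspace and using the orthogonality of $R$, we get
\[
\sum_i|z_i^s(0)|^2=\sum_i|z_i^s(k_i)|^2\le e^{-2}\sum_i|z_i^s(0)|^2+3\rho^2 .
\]
Thus $\sum_i|z_i^s(0)|^2\le4\rho^2$. Reversing time gives the same bound for the unstable components, and so $|z_i(0)|^2\le8\rho^2$. The same computation with $h=0$ and $\rho=0$ shows that the linear problem has only the zero solution. Hence the family is tame.

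Write $z_i=(u_i,v_i)$. At a critical point we have $a^j=u_j(0)$ and $\sum_iR_{il}b^i=v_l(0)$. Since $\partial_\tau R=R\,\Xi$,
\[
\partial_\tau F^R=-\sum_{l,j}\Xi_{lj}\langle v_l(0),u_j(0)\rangle=-\sum_{l<j}\Xi_{lj}\,\omega\big(z_l(0),z_j(0)\big).
\]
This is at most $C_0\rho^2$ in absolute value, and \eqref{eq:three} follows from Lemmas \ref{lem:deform} and \ref{lem:sum}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:depth}]
The last assertion is Lemma \ref{lem:ell}. For the first, split $\R^{2n}=W_c\oplus W_h$ into the sums of generalized eigenspaces of $A$ with eigenvalues on and off the unit circle. Both are symplectic subspaces. On $W_c$ write $A=U\exp N_+$, where $U$ is symplectic and semisimple, and $N_+\in\mathfrak{sp}(W_c)$ is nilpotent and commutes with $U$. The powers of $U$ are bounded. So on every invariant symplectic subspace $U$ is conjugate to a unitary map, and hence is a sum of rotations of symplectic planes. If $m=1$, then $N_+=0$ and one of the two lemmas applies directly. Assume from now on that $m\ge2$.

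\subsubsection*{Step 1: deforming $Q$}
The centralizer of $U$ in $\mathfrak{sp}(W_c)$ is a sum of algebras $\mathfrak{sp}(2d,\R)$ and $\mathfrak u(d,d')$, and the nilpotent matrix $N_+$ lies in its semisimple part. By the Jacobson--Morozov theorem for real semisimple Lie algebras \cite[Thm.~9.2.1]{CM}, this centralizer contains $Y$ and $N_-$ with
\[
[Y,N_\pm]=\pm2N_\pm,\qquad[N_+,N_-]=Y .
\]
By the representation theory of $\mathfrak{sl}_2$, both $Y$ and $N=N_++N_-$ are diagonalizable, with integer eigenvalues of absolute value at most $m-1$. Extend $N_\pm$ and $Y$ by zero on $W_h$. They commute with $A'=A\exp(-N_+)$.

For $X\in\mathfrak{sp}(2n,\R)$, let $q_X$ be the quadratic form generating $\exp(tX)$. The path $\Psi_t=\varphi_Q^t\exp(-tN_+)$ satisfies $\Psi_{t+1}=\Psi_tA'$. Therefore
\[
f_t=q_{N_-}\circ\Psi_t^{-1}\quad\text{and}\quad y_t=q_Y\circ\Psi_t^{-1}
\]
are one-periodic in $t$. For $\eps\in[0,1]$ put
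\[
Q^\eps=Q+\eps^2f,\qquad H^\eps=Q^\eps+h,\qquad N_\eps=N_++\eps^2N_- .
\]
The flow of $Q^\eps$ is $\Psi_t\exp(tN_\eps)$, and its time-one map is $A_\eps=A'\exp N_\eps$. For $\eps>0$, the symplectic map $D_\eps=\exp(\frac12(\log\eps)Y)$ satisfies
\begin{equation}\label{eq:conj}
D_\eps A_\eps D_\eps^{-1}=A'\exp(\eps N),\qquad\|D_\eps\|\le C\eps^{-(m-1)/2}.
\end{equation}
Here and below, $C$ is independent of $\eps$, $k$ and the field. By \eqref{eq:conj}, every eigenvalue of $A_\eps$ on the unit circle is an eigenvalue of $A$. So for admissible $k$ the discrete actions $F_k^\eps$ of $H^\eps$ form a tame family.

\subsubsection*{Step 2: the cost of the deformation}
We claim that
\begin{equation}\label{eq:cost}
|\beta(F_k^\eps)-\beta(F_k)|\le Ck\eps .
\end{equation}
Let $B\supset\supp h$ be a closed ball centered at the origin, and let $M$ bound $|f|$ and $|y|$ on $S^1\times B$. Let $z$ be a $k$-periodic orbit of $H^\eps$ with $\eps>0$. It meets $B$, since the origin is the only $k$-periodic orbit of $Q^\eps$. The orbit may travel far from $B$, but we only need to bound $f$ along it.

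Let $(t_0,t_1)$ be a maximal interval on which $z$ is outside $B$. There $\zeta=\Psi_t^{-1}z$ solves $\dot\zeta=N_\eps\zeta$, and so $\frac{d}{dt}q_X(\zeta)=q_{[X,N_\eps]}(\zeta)$. We have $[N_-,N_\eps]=-Y$ and $[[Y,N_\eps],N_\eps]=4\eps^2Y$. Hence, along $z$,
\[
\dot f=-y,\qquad\ddot y=4\eps^2y .
\]
Since $|y|\le M$ at $t_0$ and $t_1$, the maximum principle gives
\[
|y(t)|\le M\big(e^{-2\eps(t-t_0)}+e^{-2\eps(t_1-t)}\big).
\]
Integrating, we get $|f|\le M+M/\eps$. Therefore $|\partial_\eps H^\eps|=2\eps|f|\le4M$ along the whole orbit. This also holds for $\eps=0$, where the derivative vanishes. Now \eqref{eq:cost} follows from \eqref{eq:ds} and Lemma \ref{lem:deform}.

\subsubsection*{Step 3: the deformed system}
A single ball controls all $H^\eps$. By \eqref{eq:conj}, its image under $D_\eps$ lies in a ball of radius $\rho=C\eps^{-(m-1)/2}$. There are two cases.

Suppose that $N|_{W_c}$ has a non-zero kernel. The kernel is symplectic and $U$-invariant, and $A'\exp(\eps N)$ acts on it as $U$. So it contains a symplectic plane, independent of $\eps$, which this map rotates. Pulling the plane and its coordinates back by $D_\eps$, we obtain $\beta(F_k^\eps)\le C\eps^{-(m-1)}$ from Lemma \ref{lem:ell}.

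Otherwise $A'\exp(\eps N)$ is hyperbolic. Choose a $U$-invariant Euclidean norm on each eigenspace of $N|_{W_c}$, and adapted Euclidean norms on the stable and unstable subspaces of $W_h$. A multiple of their orthogonal sum is independent of $\eps$ and satisfies the conditions of Lemma \ref{lem:hyp} for $A'\exp(\eps N)$, with $\lambda=\eps/C$. Pulling this norm back by $D_\eps$, we obtain $\beta(F_k^\eps)\le C(\eps^{-1}+\eps^{-(m-1)}\log k)$.

Since $m\ge2$ and $k\ge2$, in both cases \eqref{eq:cost} gives
\[
\beta(F_k)\le C\big(k\eps+\eps^{-(m-1)}\log k\big).
\]
It remains to take $\eps=(\log k/k)^{1/m}$.
\end{proof}

\section{Proofs and generalizations}\label{sec:proofs}

\subsection{Proof of Theorem \ref{thm:count}}
We prove a more general statement, which also locates the actions of the orbits.

\begin{Theorem}\label{thm:dense}
Let $H$ be linear at infinity, or asymptotically linear with $A$ hyperbolic. Suppose that $\sum_x\dim\Hloc(x;\Q)\ge2$, where $x$ runs over the isolated fixed points. Then there are an interval $J$ of positive length and a constant $C>0$ with the following property. For every large prime $p$, each subinterval of $pJ$ longer than
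\[
b_p=C\,p^{1-1/m}(\log p)^{1/m}
\]
contains the action of a simple $p$-periodic orbit. If $A$ acts as a rotation on an invariant symplectic plane, one can take $b_p=C$.
\end{Theorem}

Two non-degenerate fixed points satisfy the hypothesis, and $pJ$ contains $\lfloor p|J|/(2b_p)\rfloor$ disjoint open intervals of length $2b_p$. So Theorem \ref{thm:count} follows.

\begin{proof}
By Lemma \ref{lem:cut}, we may assume that $H$ is linear at infinity. By Lemma \ref{lem:nobars}, we have $\nu(F_1,t;\Q)>0$ for some regular value $t$, and hence on a compact interval $J$ of regular values of positive length. Let $p$ be an admissible prime. By Theorem \ref{thm:depth}, $\beta(F_p)\le b_p$ over $\Z_p$.

Suppose that an interval in $pJ$ longer than $b_p$ consists of regular values of $F_p$. For $t$ in this interval, \eqref{eq:gap} and \eqref{eq:nu} give
\[
0=\nu(F_p,t;\Z_p)\ge\nu(F_1,t/p;\Q)>0,
\]
a contradiction. So the interval contains the action of a $p$-periodic orbit. This orbit is simple, because $p$ is prime and iterated fixed points have actions outside $pJ$.
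\end{proof}

For a finite fixed point set we can allow any coefficient field, in particular the field $\Z_2$ used in \cite{Gu,Li,Mas}, and include the twist condition.

\begin{Theorem}\label{thm:field}
Let $H$ be linear at infinity, or asymptotically linear with $A$ hyperbolic. Suppose that $\Fix(\varphi_H)$ is finite and that, for some field $\K$, one of the following holds:
\begin{itemize}
\item[(a)] $\sum_x\dim\Hloc(x;\K)\ge2$;
\item[(b)] some fixed point $x$ has $\Hloc(x;\K)\ne0$ and $\Delta(x)\ne\Delta_\infty$.
\end{itemize}
Then every sufficiently large prime is the period of a simple periodic orbit.
\end{Theorem}

\begin{proof}
Again we may assume that $H$ is linear at infinity. Let $p$ be a large prime, and suppose that there is no simple $p$-periodic orbit. The critical values of $F_p$ are then $p$ times those of $F_1$, so they are at least $p\gamma$ apart for some $\gamma>0$ independent of $p$. By Theorem \ref{thm:depth}, $\beta(F_p)<p\gamma$. Hence $\nu(F_p,\cdot)=0$ by \eqref{eq:gap}, and Lemma \ref{lem:nobars} applies to $F_p$.

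Next, the local homology of $F_p$ at $x^p$ is $\Hloc(x;\K)$ up to a shift of degree. We recall the argument, due to Gromoll and Meyer \cite{GM}. Since $p$ is large, no eigenvalue of $d\varphi_H(x)$ other than one is a $p$th root of unity. So the kernel of the Hessian of $F_p$ at $x^p$ lies in the fixed subspace $E_1\subset E_p$. By invariance, the Hessian preserves $E_1^\perp$, and it is non-degenerate there. Also, $\nabla F_p$ is tangent to $E_1$ along $E_1$. By the Morse lemma with parameters, $F_p$ is equivalent near $x^p$ to the sum of $pF_1$ and a non-degenerate quadratic form on $E_1^\perp$.

Now (a) contradicts Lemma \ref{lem:nobars}. In case (b), that lemma places the local homology of $x^p$ in degree $\ind L_p$, so that $|\ind x^p-\ind L_p|\le2n$. By \eqref{eq:index} we get $p\,|\Delta(x)-\Delta_\infty|\le4n$, which is false for large $p$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:AL}}
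We begin by selecting the primes.

\begin{Lemma}\label{lem:primes}
Let $\Theta\subset\R$ be finite, $r\ge1$ and $\eta>0$. The primes $p$ such that
\[
\operatorname{dist}\big(p^j\theta-(-1)^j\theta,\,\Z\big)<\eta\quad\text{for all }\theta\in\Theta\text{ and }0\le j\le r
\]
have positive lower density among all primes.
\end{Lemma}

\begin{proof}
We use the theorem of Vinogradov and Rhin \cite{Rh}: if a real polynomial $P$ has an irrational coefficient other than the constant term, then $P(p)$ is equidistributed modulo one as $p$ runs over the primes.

Choose an integer $D\ge1$ and numbers $\xi_1,\dots,\xi_d$ such that $1,\xi_1,\dots,\xi_d$ are linearly independent over $\Q$ and $\Theta\subset\frac1D\Z+\sum_i\Z\xi_i$. By Dirichlet's theorem, the primes $p\equiv-1\pmod D$ have positive density. Along these primes the vectors $(p^j\xi_i)$, $1\le j\le r$, $1\le i\le d$, are equidistributed in the torus $(\R/\Z)^{rd}$. This follows from Weyl's criterion and the quoted theorem, since expanding the congruence condition in additive characters modulo $D$ only adds rational linear terms to the polynomials. It remains to take those $p\equiv-1\pmod D$ for which this vector is close to $((-1)^j\xi_i)$.
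\end{proof}

In the next lemma, $\ind x^k$ is the Morse index of the discrete action of any cut-off of $H$ that agrees with $H$ near the one-periodic orbits. Differences of these indices are differences of Conley--Zehnder indices, so they do not depend on the cut-off or on the partition.

\begin{Lemma}\label{lem:flip}
In the setting of Theorem \ref{thm:AL}, every $p$ in a set of positive lower density among the primes has the following properties:
\begin{itemize}
\item[(i)] for $0\le j\le r$, the number $p^j$ is admissible and all $x^{p^j}$ are non-degenerate;
\item[(ii)] for any two fixed points $x,y$ and $0\le j<r$, the equality $\ind x^k=\ind y^k+1$ does not hold for both $k=p^j$ and $k=p^{j+1}$.
\end{itemize}
\end{Lemma}

\begin{proof}
Let $\Theta$ be the set of $\theta\in(0,\frac12)$ such that $e^{2\pi i\theta}$ is an eigenvalue of $d\varphi_H$ at some fixed point. The Hessian of $F_k$ at $x^k$ is block circulant. Decomposing it under $\Z_k$ gives Bott's formula \cite{Bo}:
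\[
\ind x^k=\sum_{\zeta^k=1}\Lambda_x(\zeta).
\]
Here $\Lambda_x(\zeta)$ is the index of a Hermitian matrix $B_0+\zeta B_1+\bar\zeta B_1^T$, where $B_0$ and $B_1$ are real and independent of $k$. By the linearization of \eqref{eq:grad}, this matrix is singular exactly when $\zeta$ is an eigenvalue of $d\varphi_H(x)$. So $\Lambda_x$ is locally constant on the unit circle away from these eigenvalues, in particular near $\zeta=1$, and $\Lambda_x(\bar\zeta)=\Lambda_x(\zeta)$. Hence there are integers $c_0(x)$ and $c_\theta(x)$ such that
\[
\Lambda_x(e^{2\pi i\tau})=c_0(x)+\sum_{\theta\in\Theta,\ \theta>|\tau|}c_\theta(x)\qquad\text{for }|\tau|<\tfrac12,\ |\tau|\notin\Theta .
\]
If $k$ is odd and $k\theta\notin\Z$ for all $\theta\in\Theta$, then $x^k$ is non-degenerate and
\[
\ind x^k=kc_0(x)+\sum_\theta c_\theta(x)\big(2\lfloor k\theta\rfloor+1\big)=k\alpha(x)+\sum_\theta c_\theta(x)\big(1-2\{k\theta\}\big),
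\]
where $\alpha(x)=c_0(x)+2\sum_\theta c_\theta(x)\theta$ and $\{\cdot\}$ is the fractional part.

Put $\delta(x)=\sum_\theta c_\theta(x)(1-2\theta)$. Take $\eta$ small, and let $p$ be a large prime given by Lemma \ref{lem:primes}. Then (i) holds. Moreover, $\{p^j\theta\}$ is close to $\theta$ for even $j$ and to $1-\theta$ for odd $j$. So
\[
\big|\ind x^{p^j}-p^j\alpha(x)-(-1)^j\delta(x)\big|<\tfrac14\qquad\text{for }0\le j\le r .
\]
Suppose that both equalities in (ii) hold. Since $p$ is large, the one for $k=p^{j+1}$ forces $\alpha(x)=\alpha(y)$. Then $\delta(x)-\delta(y)$ is within $\frac12$ of both $1$ and $-1$, which is impossible.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:AL}]
Let $p$ be as in Lemma \ref{lem:flip}, and suppose that none of $p,\dots,p^r$ is the period of a simple orbit. Then every $p^r$-periodic point is fixed. By Lemma \ref{lem:cut} with $k=p^r$, we may assume that $H$ is linear at infinity. For $0\le j\le r$, the function $F_{p^j}$ is then a tame Morse function whose critical points are the $r$ iterated fixed points.

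We may also assume that the fixed points have distinct actions. To arrange this, add to $H$ a small compactly supported function on $S^1\times\R^{2n}$ that is constant near the graph of each one-periodic orbit. The orbits and their indices are unchanged, and their actions shift by these constants. No new critical points of $F_{p^r}$ appear, because this function is tame and Morse.

Number the fixed points $x_1,\dots,x_r$ by increasing action. Their iterates are ordered in the same way by each $F_{p^j}$. We work over $\Z_p$ and label the bars of $F_{p^j}$ by pairs $(a,b)$ with $1\le a<b\le r$. Since $r\ge2$ and only one critical point is unpaired, each $F_{p^j}$ has a bar. Let $d_j$ be the smallest value of $b-a$ among its bars, so that $1\le d_j\le r-1$.

We claim that $d_j<d_{j+1}$ for $0\le j<r$. Let $(a,b)$ be a bar of $F_{p^{j+1}}$ with $b-a=d_{j+1}$. Apply \eqref{eq:smith} to $F_{p^{j+1}}$, its restriction $pF_{p^j}$, and an interval containing exactly the critical values of the iterates of $x_a,\dots,x_b$. The two functions have the same number of critical points in this interval. So by \eqref{eq:window}, the function $pF_{p^j}$ has at least as many bars there as $F_{p^{j+1}}$. Thus $F_{p^j}$ has a bar $(a',b')$ with $a\le a'<b'\le b$. The indices of the two ends of a bar differ by one, so Lemma \ref{lem:flip}(ii) gives $(a',b')\ne(a,b)$. This proves the claim.

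We conclude that $1\le d_0<d_1<\dots<d_r\le r-1$, a contradiction.
\end{proof}

\subsection{Asymptotically unitary systems}
The explicit constant in Lemma \ref{lem:ell} also lets us drop the twist condition for decaying perturbations of unitary flows with degenerate fixed points. The strategy of cutting off at a radius that depends on the period is modeled on \cite{Mas}.

\begin{Theorem}\label{thm:unitary}
Suppose that $\varphi_Q^t$ is unitary for all $t$, and that $|z|\,|\nabla h_t(z)|\to0$ as $|z|\to\infty$, uniformly in $t$. If $\Fix(\varphi_H)$ is finite and condition {\rm(a)} or {\rm(b)} of Theorem \ref{thm:field} holds, then infinitely many primes are periods of simple periodic orbits.
\end{Theorem}

\begin{proof}
Put $\kappa(R)=\sup_{t,\,|z|\ge R/2}|z|\,|\nabla h_t(z)|$. Let $c_R(t)$ be the value of $h_t$ at a chosen point of norm $R$, and set
\[
h_R=\chi_R\cdot(h-c_R),\qquad H_R=Q+h_R+c_R .
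\]
Then $H_R=H$ for $|z|\le R$. On the annulus $R\le|z|\le2R$ we have $|h-c_R|\le C\kappa(R)$, and so $|z|\,|\nabla h_R|\le C\kappa(R)$ for $|z|\ge R/2$. Define $R=R(p)$ by $R^2=p\max\{p^{-1/2},\kappa(p^{1/4})^{1/2}\}$. Then $R\to\infty$, $R^2=o(p)$ and $p\,\kappa(R)=o(R^2)$.

By Lemma \ref{lem:primes}, there are infinitely many primes for which $A^p$ is close to $A^{-1}$, so that $\|(A^p-I)^{-1}\|$ is uniformly bounded. Let $p$ be a large one. Consider a trajectory of $H$ or $H_R$ starting, at any time, at a point with $|z|\ge R$. While $|z|\ge R/2$, the derivative of $|z|^2$ is at most $C\kappa(R)$ in absolute value. So the trajectory stays in that region for time $p$, and it deviates from the trajectory of $Q$ by at most $Cp\,\kappa(R)/R=o(R)$. Hence it is not $p$-periodic. Thus $H$ and $H_R$ have the same $p$-periodic orbits and coincide near them.

The term $c_R$ only adds a constant to the discrete action, and the ball of radius $2R$ controls $Q+h_R$. By Lemma \ref{lem:ell}, the function $F_p$ for $H_R$ has boundary depth at most $4C_0R^2=o(p)$. The proof of Theorem \ref{thm:field} now applies to $H_R$, with this bound in place of Theorem \ref{thm:depth}.
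\end{proof}

\end{document}
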